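\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[sort]{cite}
\usepackage{fullpage}

\newcommand{\prob}[1]{\mathbb P\left [ #1 \right ]}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\val}{\mathsf{val}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A Note on Stream Algorithms versus Sketches for Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We compare the power of single-pass stream algorithms and of sketches for estimating the value of a constraint satisfaction problem (CSP). Recall that an instance $\Psi$ is a list of constraints, each applying a predicate from a fixed finite family to distinct variables among $n$, and that $\val(\Psi)$ is the largest fraction of the constraints that one assignment satisfies. An $\alpha$-approximation outputs a number in $[\alpha\val(\Psi),\val(\Psi)]$ with probability at least $2/3$. A \emph{sketch} is a stream algorithm whose state on a concatenation of two streams can be computed from its states on the two parts. See \cite{Sudan,Singer} for surveys of CSPs in the stream model.

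The central result for small space is due to Chou, Golovnev, Sudan, and Velusamy \cite{CGSV}. For every CSP, they determined the best ratio that sketches can achieve in $o(\sqrt n)$ space\footnote{Space is measured in bits. Streams are insertion-only, arbitrarily ordered, of length polynomial in $n$, and may repeat a constraint. Unless stated otherwise, hidden constants may depend on the CSP and on $\epsilon$.} and showed that polylogarithmic space suffices to approach it. Their lower bound extends to general stream algorithms in special cases, and whether a stream algorithm can ever beat it has remained open \cite{Singer,STV}. Two test cases appear as Conjectures 6 and 7 in Singer's list \cite{Singer}. For Max-3AND, Boyland et al.~\cite{BHPSV} found the sketching ratio to be $2/9$. They ruled out stream algorithms only above roughly $2/9+0.0141$, and proved that the existing technique cannot close the gap. For Max-$k$Monarchy with $k\geq 5$, sketches cannot beat the trivial ratio $1/2$ \cite{CGSSV}. The conjectures say that both bounds hold for all stream algorithms.\footnote{Recent work characterizes what is possible in space close to linear in terms of the basic linear program \cite{STV,FMW,ABF}. That is a different threshold. For example, the linear program achieves ratio $1/4$ for Max-3AND \cite{Trevisan}.}

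We settle the general question and both conjectures.
\begin{itemize}
\item Stream algorithms can beat sketches. There are CSPs of arity two on which $o(\sqrt n)$-space sketches cannot improve on the trivial ratio, while an $O(\log n)$-space stream algorithm improves on it by an arbitrarily large factor (Theorem \ref{thm:sep}).
\item For every symmetric Boolean predicate applied to literals, beating the sketching ratio in one pass requires $\Omega(\sqrt n)$ space. In particular, $2/9$ is optimal for Max-3AND (Corollary \ref{cor:sym}).
\item For every $k\geq 5$, beating $1/2$ for Max-$k$Monarchy in one pass requires $\Omega(\sqrt n)$ space (Corollary \ref{cor:mon}).
\end{itemize}
Our separating CSPs have large alphabets, and we do not know whether there is a Boolean one.

All three results start from the idea behind the matching size estimator of McGregor and Vorotnikova \cite{MV}, who built on Cormode et al.~\cite{CJMM}. That estimator judges an edge only by the edges that arrive \emph{later} at its endpoints, so it can be evaluated on a sampled edge with a few counters. (Counting the later occurrences of a sampled item goes back to \cite{AMS}.) We first use the idea directly, by decoding the variables of a sampled constraint from their later occurrences. We then treat it as the attack that a lower bound must withstand. We reveal to the algorithm when and how every variable will be used later, and construct streams on which this knowledge does not help. New streams are needed, since unpublished work of Saxena, reported in \cite{Singer}, shows that a stream algorithm breaks the Max-3AND instances used against sketches. Our streams draw constraints around a planted assignment as in \cite{CGSV}, and their analysis uses hypercontractivity in the manner of \cite{GKKRW,KKS}. The new ingredient is the order in which each variable is used.

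\section{Results}

We begin with instances in which every constraint has two variables and between one and three satisfying pairs. For a variable $v$ of a constraint $C$, let $\Lambda(C,v)$ be the set of values that $v$ takes in the satisfying pairs of $C$. Consider the following experiment. Pick a uniformly random constraint $C$. Independently for each variable $v$ of $C$, pick a uniformly random constraint $C'$ containing $v$ from the part of the stream that starts with $C$, and give $v$ a uniformly random value from $\Lambda(C',v)$. Let $Z(\Psi)$ be the probability that the two values satisfy $C$.

\subsection{An Estimator Based on Later Constraints} The quantity $Z(\Psi)$ determines $\val(\Psi)$ up to a polynomial that does not depend on the alphabet.

\begin{theorem}\label{thm:Z}
$\val(\Psi)^3/243\leq Z(\Psi)\leq 3\val(\Psi)^{1/3}$.
\end{theorem}

\begin{proof}
Let $m$ be the number of constraints and $\deg(v)$ the number that contain $v$, so that $\sum_v\deg(v)=2m$.

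For the left inequality, fix an optimal assignment and set $\delta=\val(\Psi)/3$. Call a satisfied constraint $C$ \emph{early} if, for both of its variables $v$, at least $\delta\deg(v)$ satisfied constraints containing $v$ appear from $C$ onward. Each $v$ disqualifies at most $\delta\deg(v)$ satisfied constraints, so at least $3\delta m-2\delta m=\delta m$ constraints are early. If $C$ is early, each of its variables independently receives its optimal value with probability at least $\delta/3$. Hence $Z(\Psi)\geq \delta^3/9$.

For the right inequality, set $\delta=Z(\Psi)/3$. Let every variable $v$ independently pick a uniformly random constraint $C'$ containing it from the \emph{whole} stream, and then a uniformly random value from $\Lambda(C',v)$. For all but $2\delta m$ constraints $C$, both variables $v$ of $C$ occur at least $\delta\deg(v)$ times from $C$ onward. For such a $C$, both picks land in that part of the stream with probability at least $\delta^2$, and then the values are distributed as in the experiment. Hence $\val(\Psi)\geq\delta^2(Z(\Psi)-2\delta)=\delta^3$.
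\end{proof}

\subsection{An Algorithm That Beats Every Sketch}
The algorithm in Figure \ref{fig:alg} carries out the experiment by reservoir sampling. It returns $1$ with probability $Z(\Psi)$ and stores one constraint, two values, and three counters.

\begin{figure}[t]
\begin{center}
\fbox{
\begin{minipage}{6in}
\noindent {\bf Algorithm 1: {\sc Testing a Random Constraint}}
\begin{enumerate}
\item Set $m\leftarrow 0$
\item When a constraint $C'$ arrives:
\begin{enumerate}
\item Increment $m$. With probability $1/m$, set $C\leftarrow C'$ and $c_v\leftarrow 0$ for both variables $v$ of $C$
\item For each variable $v$ of $C$ that occurs in $C'$:
\begin{itemize}
\item Increment $c_v$
\item With probability $1/c_v$, set $y_v$ to a uniformly random element of $\Lambda(C',v)$
\end{itemize}
\end{enumerate}
\item Return $1$ if the two values $y_v$ satisfy $C$, and $0$ otherwise
\end{enumerate}
\end{minipage}
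}
\end{center}
\caption{An unbiased estimator of $Z(\Psi)$.}\label{fig:alg}
\end{figure}

Against sketches we use the lower bound of \cite{CGSV}, which reads as follows. Let $\mathcal F$ be a family of $k$-ary predicates over a finite alphabet $\Sigma$. Let $\mathcal Y$ and $\mathcal N$ be distributions of pairs $(f,a)\in\mathcal F\times\Sigma^k$ such that, for each $i$, the law of $(f,a_i)$ is the same under both. Suppose that $\E_{\mathcal Y}f(a)\geq\gamma$. Suppose also that $\E_{\mathcal N}f(y)\leq\beta$ for every collection $(P_\sigma)_{\sigma\in\Sigma}$ of distributions on $\Sigma$, where the $y_i\sim P_{a_i}$ are drawn independently. Then for every $\epsilon>0$, a sketch that distinguishes $\val(\Psi)\geq\gamma-\epsilon$ from $\val(\Psi)\leq\beta+\epsilon$ needs $\Omega(\sqrt n)$ space.

For an integer $q\geq 2$, let $\Sigma$ be the disjoint union of $\Sigma_0$ and $\Sigma_1$, where $|\Sigma_0|=q$ and $|\Sigma_1|=2q^2$. Let $\mathcal F_q$ consist of the predicates on $\Sigma^2$ that have at most three satisfying pairs, at least one of which lies in $\Sigma_0^2$. A random assignment from $\Sigma_0$ shows that every instance has value at least $q^{-2}$, so the ratio $q^{-2}$ is trivial.

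\begin{theorem}\label{thm:sep}
The CSP defined by $\mathcal F_q$ has a single-pass $(q^{-16/9}/12)$-approximation in $O(\log n)$ space. For every $\epsilon>0$, a sketch that $(q^{-2}+\epsilon)$-approximates it needs $\Omega(\sqrt n)$ space.
\end{theorem}

\begin{proof}
Since $Z(\Psi)\geq q^{-6}/243$, a constant number of independent copies of Algorithm 1 yield a number $\tilde Z$ that lies in $[Z(\Psi)/2,Z(\Psi)]$ with probability at least $2/3$. Output $\max(q^{-2},\tilde Z^3/27)$. By Theorem \ref{thm:Z} this is at most $\val(\Psi)$ and at least
\[
\max\left(q^{-2},\frac{\val(\Psi)^9}{8\cdot 3^{18}}\right)\geq \left(q^{-2}\right)^{8/9}\left(\frac{\val(\Psi)^9}{8\cdot 3^{18}}\right)^{1/9}\geq \frac{q^{-16/9}}{12}\val(\Psi)\ .
\]

For the lower bound, draw $a,b,c,d\in\Sigma_1$ and $e,e'\in\Sigma_0$ uniformly and independently, and let $f$ be satisfied exactly by $(a,c)$, $(b,d)$, and $(e,e')$. Under $\mathcal Y$, pair $f$ with $(a,c)$ or $(b,d)$ according to a fair coin. Under $\mathcal N$, pair it with $(a,d)$ or $(b,c)$. The marginals agree and $\gamma=1$.

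By symmetry it suffices to bound $\E_{\mathcal N}f(y)$ when the pair is $(a,d)$. Then $(a,y_1)$ and $(d,y_2)$ are independent of each other and of $b,c,e,e'$. Let $p=\prob{y_1\in\Sigma_0}=\prob{y_2\in\Sigma_0}$. The pair $y$ equals $(e,e')$ with probability $p^2/q^2$, and equals each of $(a,c)$ and $(b,d)$ with probability at most $(1-p)^2/(2q^2)$. The total is at most $q^{-2}$, so we may take $\beta=q^{-2}$.
\end{proof}

\subsection{Streams in Which Later Constraints Do Not Help}\label{sec:hard}
From now on we fix $f:\{\pm1\}^k\to\{0,1\}$, and each constraint applies $f$ to literals $\pm x_v$ of $k$ distinct variables. Extend $f$ multilinearly to $[-1,1]^k$. For a distribution $D$ on $\{\pm1\}^k$, define
\[
\gamma(D)=\E_{a\sim D}f(a) \qquad\mbox{and}\qquad \beta(D)=\max_{\theta\in[-1,1]}\E_{a\sim D}f(\theta a)\ .
\]
Call $(D_Y,D_N)$ a \emph{two-level pair} if there are $b\in[0,1)$ and a distribution $w$ on $\{\pm b,\pm1\}^k$ such that
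\[
D_Y=\sum_\mu w(\mu)D_Y^\mu \qquad\mbox{and}\qquad D_N=\sum_\mu w(\mu)D_N^\mu\ ,
\]
where $D_Y^\mu$ and $D_N^\mu$ are distributions on $\{\pm1\}^k$ with mean vector $\mu$. We will show that value $\gamma(D_Y)$ is then hard to tell from value $\beta(D_N)$. Chou et al.~\cite{CGSV} proved this for \emph{padded one-wise pairs}, which is the case where $w$ is supported on $\{0\}^k\cup\{\pm1\}^k$.

Let $\sgn 0=1$. Mixing each $D_Y^\mu$ and $D_N^\mu$ with weight $\delta$ of the point $(\sgn\mu_1,\dots,\sgn\mu_k)$ turns $b$ into $(1-\delta)b+\delta$ and changes $\gamma$ and $\beta$ by at most $\delta$. We may therefore assume that $b$ is rational and positive. Set
\[
\rho=(1+b)/2 \qquad\mbox{and}\qquad r=\rho/(1-\rho)>1\ .
\]
Fix $\epsilon>0$. Let $H$ and $S$ be large integer constants, and let $A\geq S$ be an integer such that $Ar^{h-1}$ is an integer for all $h\in[H]$.

Every variable will receive a \emph{schedule}, which consists of a class and a list of entries. The entries say when the variable may be used, and \emph{they are numbered from the latest to the earliest}. A random schedule is generated in three steps.
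\begin{enumerate}
\item \emph{The class $\kappa=(\chi,L,\sigma)$.} Choose $\chi\in\{\pm1\}$ uniformly and put $\chi_h=(-1)^{h-1}\chi$. Independently choose $L\in[H]$ with $\prob{L\geq h}=r^{-(h-1)}$ for $h\in[H]$. If $L<H$, the \emph{planted value} is $\sigma=\chi_L$. If $L=H$, it is $\chi_H$ with probability $\rho$ and $-\chi_H$ otherwise.
\item \emph{Kinds and signs.} The list starts with $L$ runs, where run $h$ consists of $Ar^{h-1}$ entries of kind \emph{open} and sign $\chi_h$. It ends with $Ar^{L-1}$ entries of kind \emph{fixed} and sign $\sigma$. The \emph{truth value} of an entry is $\sigma$ times its sign. Let $\ell_\kappa$ be the length of the list, and set
\[
d=\max_\kappa\ell_\kappa\ ,\qquad M=dS\ ,\qquad T=dM^S\ .
\]
\item \emph{Positions and times.} Entry $j$ has a uniform position $i_j\in[k]$ and a time $t_j$. To generate the times, choose a uniform \emph{scale} $u\in[S]$ and a uniform $t_1\in[2T]$, and let $t_{j+1}=t_j-\xi_j$ with steps $\xi_j$ uniform in $[M^u]$. All these draws use fresh randomness.
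\end{enumerate}
For Max-3AND we will have $\rho=2/3$ and $r=2$. Going backward in time, the runs then alternate in sign and double in length, and each is the final one with probability $1/2$. The fixed entries reveal $\sigma$, so they come earliest in the stream, as the padding does in \cite{CGV,CGSV}.

There are constantly many schedules, and their probabilities are rational. By leaving $O(1)$ variables unused, we may assume that $n$ is a multiple of their common denominator. Allocate schedules to the $n$ variables uniformly at random, subject to each schedule having frequency exactly equal to its probability. A \emph{pool} is the set of variables having an entry with a specified time, position, kind, sign, and truth value. A variable has at most one entry at each time.

For $D\in\{D_Y,D_N\}$, the stream $\Psi(D)$ has phases $t=1,\dots,T$. Entries with times outside $[T]$ are never used. Phase $t$ consists of $\lceil 4n/\epsilon^2\rceil$ constraints, each drawn independently as follows.
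\begin{enumerate}
\item Draw $\mu\sim w$, then $a\sim D^\mu$, and a uniform $s\in\{\pm1\}^k$. Put $\eta_i=\sgn\mu_i$ and $\tau_i=\eta_ia_i$. Position $i$ is \emph{open} if $|\mu_i|=b$ and \emph{fixed} otherwise. Note that $\prob{\tau_i=1\mid\mu}$ is $\rho$ at open positions and $1$ at fixed positions.
\item For each $i$, draw $v_i$ uniformly from the pool with time $t$, position $i$, the kind of position $i$, sign $s_i$, and truth value $\tau_i$.
\item Output the constraint $f(\eta_1s_1x_{v_1},\dots,\eta_ks_kx_{v_k})$.
\end{enumerate}
The $v_i$ are distinct, and under the planted values the $i$th literal equals $a_i$. The steps of a schedule sum to less than $T$. Hence for $t\in[T]$ we have $t_j=t$ if and only if $t_j\equiv t \pmod{2T}$, and
\begin{equation}\label{eq:unif}
\prob{i_j=i,\ t_j=t\mid\kappa}=\frac{1}{2kT}\qquad\mbox{for all } j\leq \ell_\kappa,\ i\in[k],\ t\in[T]\ .
\end{equation}
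In particular, every pool that we draw from has size $\Omega(n)$.

The \emph{future at time $t$} of a schedule lists the time, position, kind, and sign of every entry whose time is at least $t$. The next lemma is the purpose of the alternating runs.

\begin{lemma}\label{lem:future}
Condition a random schedule on any future at time $t$ that has an open entry at time $t$. Then that entry has truth value $1$ with probability exactly $\rho$.
\end{lemma}

\begin{proof}
Let $p_h=\prob{\sigma=\chi_h\mid \chi,\ L\geq h}$. Then $p_H=\rho$, and for $h<H$,
\[
p_h=\left(1-\frac1r\right)+\frac1r(1-p_{h+1})=1-\frac{p_{h+1}}{r}\ .
\]
Since $\rho/r=1-\rho$, every $p_h$ equals $\rho$. Now suppose the given future has $j$ entries. The $j$th is open, so all are open, and $j$ determines the run $h$ that contains the $j$th. The given kinds and signs occur exactly when $\chi$ has a specified value and $L\geq h$. The given times and positions have the same probability under all such classes. So the probability in question is $p_h$.
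\end{proof}

\subsection{The Two Streams Look Alike}
Let $\pi$ be the distribution on $\{\pm1\}$ with $\pi(1)=\rho$. For a function $F$ on $\{\pm1\}^U$, write $\hat F(J)$ for its coefficients in the orthonormal Fourier basis of $\pi^U$, and $F^{=j}$ for its part of degree $j$. Hypercontractivity \cite[Theorem 10.21]{ODonnell} gives $\|g\|_B\leq (B/(1-\rho))^{j/2}\|g\|_2$ whenever $g$ has degree at most $j$ and $B\geq 2$. If $0\leq F\leq 2^B$ and $\E F=1$, then $\|F\|_{B/(B-1)}\leq 2$. Applying H\"older's inequality to $\|F^{=j}\|_2^2=\E[F\cdot F^{=j}]$ therefore yields the standard bound
\begin{equation}\label{eq:level}
\sum_{|J|=j}\hat F(J)^2\leq 4\left(\frac{B}{1-\rho}\right)^j\ .
\end{equation}

\begin{lemma}\label{lem:alike}
There is a constant $c>0$ such that, for large $n$, the final states of any deterministic single-pass algorithm with $c\sqrt n$ bits of space on $\Psi(D_Y)$ and on $\Psi(D_N)$ are at total variation distance at most $1/5$.
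\end{lemma}

\begin{proof}
Let $\Phi_t$ record the futures at time $t$ of all $n$ variables. Given $t$, $\mu$, and $s$, let $U_i$ be the set of variables having an entry with time $t$, position $i$, the kind of position $i$, and sign $s_i$. The sets $U_i$ are disjoint, have size $\Omega(n)$, and are determined by $\Phi_t$. Define a \emph{reference} stream by allocating schedules and drawing $\mu$ and $s$ as before, but drawing each $v_i$ uniformly from $U_i$. It does not depend on $D$, so it suffices to show that each $\Psi(D)$ gives a final state within distance $1/10$ of the one that it gives.

Consider one draw $X=(\mu,s,v_1,\dots,v_k)$ in phase $t$ of $\Psi(D)$, and let $W$ be the state just before it. Let $U$ be the set of variables with an open entry at time $t$, and let $z\in\{\pm1\}^U$ list the truth values of those entries. Group $U$ by future. By Lemma \ref{lem:future} and the exact frequencies, exactly a $\rho$ fraction of each group has $z_v=1$, and given $\Phi_t$ the vector $z$ is uniform subject to this. In other words, $z$ has law $\pi^U$ conditioned on constantly many independent binomial variables equalling their means. That event has probability $n^{-O(1)}$.

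Let $O$ be the set of open positions of $\mu$, and let $R_\mu$ be the density of $(\tau_i)_{i\in O}$ with respect to $\pi^O$. Each of these $\tau_i$ has law $\pi$, so $R_\mu$ has no Fourier coefficients of degree one. For $i\in O$, the pool with truth value $\tau_i$ is a $\pi(\tau_i)$ fraction of $U_i$. For $i\notin O$ the pool is all of $U_i$. Hence, given the schedules, the earlier draws, $\mu$, and $s$, the tuple $(v_1,\dots,v_k)$ has density $R_\mu((z_{v_i})_{i\in O})$ with respect to the uniform distribution on $U_1\times\dots\times U_k$.

Now condition only on $(\Phi_t,W)$, and let $F$ be the conditional density of $z$ with respect to $\pi^U$. Averaging over $z$ shows that the density of $X$ with respect to a reference draw is
\begin{equation}\label{eq:density}
1+\sum_{J\subseteq O,\ |J|\geq2}\hat R_\mu(J)\,\hat F(\{v_i:i\in J\})\ .
\end{equation}
Call a state \emph{rare} if its probability given $\Phi_t$ is below $2^{-c\sqrt n}n^{-2}$. The state is rare with probability at most $n^{-2}$, and \eqref{eq:density} is always $O(1)$ because it is an average of values of $R_\mu$. If the state is not rare, then $F\leq 2^B$ with $B=c\sqrt n+O(\log n)$. The Kullback--Leibler divergence is at most the $\chi^2$-divergence, which is the mean square of the sum in \eqref{eq:density} under a reference draw. Since the $U_i$ are disjoint and of size $\Omega(n)$, Cauchy--Schwarz and \eqref{eq:level} bound it by
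\[
O\Big(\sum_{j=2}^k (B/n)^j\Big)=O(B^2/n^2)\ .
\]
So the expected divergence of $X$ from a reference draw, given $(\Phi_t,W)$, is $O(B^2/n^2)$.

Finally, follow the divergence between the laws of $(\Phi_t,W)$ under $\Psi(D)$ and under the reference stream. It starts at zero. In the reference stream $X$ is independent of $W$ given $\Phi_t$, and in both streams the next state is the same function of $(W,X)$. By the chain rule and data processing, each constraint adds $O(B^2/n^2)$. Moving to the next phase adds nothing, because $\Phi_{t+1}$ is a function of $\Phi_t$. There are $O(n)$ constraints, so the final divergence is $O(c^2)+o(1)$, with a hidden constant independent of $c$. For small $c$, Pinsker's inequality gives distance at most $1/10$.
\end{proof}

\subsection{The Two Streams Have Different Values}
An assignment may depend on the times in a variable's schedule, and could try to use them to treat different runs differently. The random scale prevents this. In the next lemma, times are read modulo $2T$.

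\begin{lemma}\label{lem:smooth}
Fix a class with $\ell$ entries, and let $\phi$ be any $[-1,1]$-valued function of the scale, times, and positions. There is a function $g:\Z_{2T}\to[-1,1]$ such that
\[
\sum_{j=1}^{\ell}\E\left[\big(\E[\phi\mid i_j,t_j]-g(t_j)\big)^2\right]=O(1+\ell/S)\ ,
\]
where the hidden constant is absolute.
\end{lemma}

\begin{proof}
Let $F_j(t)=\E[\phi\mid t_j=t]$ and $\Delta_j=\E[\phi\mid i_j,t_j]-F_j(t_j)$. Averaging $\Delta_j$ over $i_j$ alone gives zero, and no other $\Delta_{j'}$ depends on $i_j$. So the $\Delta_j$ are orthogonal. Also $\E[\phi\Delta_j]=\E[\Delta_j^2]$, and Bessel's inequality gives $\sum_j\E[\Delta_j^2]\leq1$.

Take $g=\frac1\ell\sum_jF_j$. As each $t_j$ is uniform on $\Z_{2T}$, it remains to bound $\sum_j\|F_j-g\|_2^2$. The average minimizes the sum of squared distances, so we may replace $g$ in this sum by any complex function $g'$.

Write $e(x)=\exp(2\pi\sqrt{-1}\,x)$, and let $\omega$ range over the multiples of $1/(2T)$ in $(-1/2,1/2]$. Let $\phi_\omega$ be the average of $\phi\cdot e(-\omega t_1)$ over $t_1$, with the scale, steps, and positions held fixed. Put $V_{u,\omega}=\E[|\phi_\omega|^2\mid u]$. Parseval's identity gives $\sum_\omega V_{u,\omega}\leq1$ for each $u$. With $Y_j=e(\omega(\xi_1+\dots+\xi_{j-1}))$, the Fourier coefficients of $F_j$ are
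\[
\hat F_j(\omega)=\E[\phi\cdot e(-\omega t_j)]=\frac1S\sum_{u=1}^Sc_{u,j}\ ,\qquad\mbox{where } c_{u,j}=\E[\phi_\omega Y_j\mid u]\ .
\]
Fix $\omega$ and sort the scales into three groups.
\begin{itemize}
\item Call $u$ \emph{slow} if $|\omega|M^u<1/M$. Then $|Y_j-1|\leq 7d/M=7/S$, so $|c_{u,j}-c_{u,1}|^2\leq 49V_{u,\omega}/S^2$.
\item Call $u$ \emph{fast} if $|\omega|M^u\geq1$. Summing a geometric series gives $|\E[e(\omega\xi_1)\mid u]|\leq 1/(2|\omega|M^u)\leq1/2$. So entry $(j,j')$ of the Gram matrix of $Y_1,\dots,Y_\ell$ has modulus at most $2^{-|j-j'|}$. This matrix has norm at most $3$, and hence $\sum_j|c_{u,j}|^2\leq3V_{u,\omega}$.
\item At most one scale is neither slow nor fast. For it we use $|c_{u,j}|^2\leq V_{u,\omega}$.
\end{itemize}
Define $g'$ by $\hat g'(\omega)=\frac1S\sum_{u\text{ slow}}c_{u,1}$. Splitting $\hat F_j(\omega)-\hat g'(\omega)$ into the three groups and using Cauchy--Schwarz,
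\[
\sum_{j=1}^\ell|\hat F_j(\omega)-\hat g'(\omega)|^2\leq 3\left(\frac{49\ell}{S^2}+3+\frac{\ell}{S}\right)\cdot\frac1S\sum_{u=1}^SV_{u,\omega}\ .
\]
Summing over $\omega$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:value}
Fix the allocation of schedules and an assignment $x\in\{\pm1\}^n$. The expected fraction of the constraints of $\Psi(D)$ that $x$ satisfies is at most $\beta(D)+O(1/H+1/\sqrt S)$. Here and in the proof, hidden constants depend only on $k$ and $b$.
\end{lemma}

\begin{proof}
We first find the mix of classes in a pool. The \emph{label} $\lambda$ of an entry consists of its kind, its sign $s$, and its truth value $\tau$, where $\tau=1$ for fixed entries. Let $N_\lambda(\kappa)$ be the number of entries with label $\lambda$ in class $\kappa$, and let $N_\lambda=\sum_\kappa\prob{\kappa}N_\lambda(\kappa)$. By \eqref{eq:unif}, class $\kappa$ makes up a fraction $\nu_\lambda(\kappa)=\prob{\kappa}N_\lambda(\kappa)/N_\lambda$ of any pool with label $\lambda$ and time in $[T]$.

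Only classes with $\sigma=s\tau$ contribute. For each $L<H$ there is exactly one class $\kappa(L,\sigma)$ with $L$ runs and planted value $\sigma$, and it has probability $\frac12(1-1/r)r^{-(L-1)}$. For $\sigma=s\tau$,
\[
N_\lambda(\kappa(L,\sigma))=Ar^{L-1}\cdot
\begin{cases}
1 & \mbox{if $\lambda$ is fixed,}\\
1+r^{-2}+r^{-4}+\cdots & \mbox{if $\lambda$ is open and $\tau=1$,}\\
r^{-1}+r^{-3}+\cdots & \mbox{if $\lambda$ is open and $\tau=-1$,}
\end{cases}
\]
where the sums include the powers $r^{-h}$ with $h<L$. So this class contributes $A(c_\lambda+O(r^{-L}))$ to $N_\lambda$, where $c_\lambda>0$ depends only on $\lambda$ and $r$. The classes with $L=H$ contribute $O(A)$. Consequently, for large $H$, we have $N_\lambda=\Theta(AH)$ and $\E[\ell_\kappa]=\sum_\lambda N_\lambda=O(AH)$. Moreover, $\nu_\lambda$ is within total variation distance $O(1/H)$ of the uniform distribution on $\{\kappa(L,s\tau):L<H\}$.

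Next we estimate the mean $y(t,i,\lambda)$ of $x$ over the pool with time $t$, position $i$, and label $\lambda$. Let $\phi$ map each schedule to the mean of $x$ over the variables that have it, and let $G_{\kappa,j}(i,t)=\E[\phi\mid\kappa,\ i_j=i,\ t_j\equiv t]$. By \eqref{eq:unif},
\[
y(t,i,\lambda)=\frac1{N_\lambda}\sum_\kappa\prob{\kappa}\sum_{j\text{ with label }\lambda}G_{\kappa,j}(i,t)\ .
\]
Let $g_\kappa$ be the function that Lemma \ref{lem:smooth} provides for class $\kappa$. Restricting the expectation there to one position and to times in $[T]$ costs a factor of at most $2k$. Since $\ell_\kappa\geq A\geq S$, Cauchy--Schwarz gives, for each $i$,
\[
\frac1T\sum_{t=1}^T\sum_{j=1}^{\ell_\kappa}|G_{\kappa,j}(i,t)-g_\kappa(t)|=O(\ell_\kappa/\sqrt S)\ .
\]
Thus, on average over $t$, the mean $y(t,i,\lambda)$ differs from $\sum_\kappa\nu_\lambda(\kappa)g_\kappa(t)$ by $O(\E[\ell_\kappa]/(N_\lambda\sqrt S))=O(1/\sqrt S)$. Let $\bar y(t,\sigma)$ be the average of $g_{\kappa(L,\sigma)}(t)$ over $L<H$. We have shown that
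\begin{equation}\label{eq:pool}
\frac1T\sum_{t=1}^T|y(t,i,\lambda)-\bar y(t,s\tau)|=O(1/H+1/\sqrt S)\ .
\end{equation}

Given $t,\mu,a,s$, the $v_i$ are drawn independently from pools with certain labels $\lambda_i$. So $x$ satisfies the constraint with probability $f\big((\eta_is_i\,y(t,i,\lambda_i))_{i\in[k]}\big)$. The function $f$ is $1$-Lipschitz in each coordinate and there are six labels. By \eqref{eq:pool}, replacing each $y(t,i,\lambda_i)$ by $\bar y(t,s_i\tau_i)$ changes the overall expectation by $O(1/H+1/\sqrt S)$. After the replacement, the $i$th argument depends on $s$ only through $s_i$, and its average over $s_i$ is
\[
\eta_i\tau_i\theta_t=a_i\theta_t\ ,\qquad\mbox{where }\theta_t=\frac{\bar y(t,1)-\bar y(t,-1)}2\in[-1,1]\ .
\]
By multilinearity, the expectation in phase $t$ becomes $\E_{a\sim D}f(\theta_ta)\leq\beta(D)$.
\end{proof}

\subsection{Tight Lower Bounds}
Lemmas \ref{lem:alike} and \ref{lem:value} combine to give our general lower bound.

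\begin{theorem}\label{thm:lower}
Let $(D_Y,D_N)$ be a two-level pair and let $\epsilon>0$. Any single-pass algorithm that distinguishes $\val(\Psi)\geq\gamma(D_Y)-\epsilon$ from $\val(\Psi)\leq\beta(D_N)+\epsilon$ with probability at least $2/3$ needs $\Omega(\sqrt n)$ space.
\end{theorem}

\begin{proof}
Since $\epsilon$ is arbitrary, we may take $b$ rational and positive as in Section \ref{sec:hard}. Choose $H$ and $S$ so that the error in Lemma \ref{lem:value} is at most $\epsilon/2$. Given the schedules, the $m\geq4n/\epsilon^2$ constraints are independent. By Hoeffding's inequality and a union bound over assignments,
\[
\prob{\val(\Psi(D_N))>\beta(D_N)+\epsilon}\leq2^n\exp(-\epsilon^2m/2)=o(1)\ .
\]
The planted values satisfy each constraint of $\Psi(D_Y)$ independently with probability $\gamma(D_Y)$, so $\val(\Psi(D_Y))\geq\gamma(D_Y)-\epsilon$ with probability $1-o(1)$. Hence, for some fixing of the algorithm's random bits, its acceptance probabilities on the two streams differ by at least $1/3-o(1)$. By Lemma \ref{lem:alike}, it uses more than $c\sqrt n$ bits.
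\end{proof}

A predicate is \emph{symmetric} if it is invariant under permuting its inputs. For a symmetric $f$ that is not identically zero, let $\alpha(f)$ be the infimum of $\beta(D_N)/\gamma(D_Y)$ over permutation-invariant distributions $D_Y,D_N$ with equal means. Chou et al.~showed that an $O(\log n)$-space sketch achieves ratio $\alpha(f)-\epsilon$ for every $\epsilon>0$ (see \cite[Section 2.1]{BHPSV}).

\begin{corollary}\label{cor:sym}
For every such $f$ and every $\epsilon>0$, a single-pass $(\alpha(f)+\epsilon)$-approximation needs $\Omega(\sqrt n)$ space. In particular, so does a single-pass $(2/9+\epsilon)$-approximation of Max-3AND.
\end{corollary}

\begin{proof}
Take a pair as in the definition of $\alpha(f)$ with $\beta(D_N)/\gamma(D_Y)<\alpha(f)+\epsilon$. All coordinates of the common mean vector are equal, so this is a two-level pair with $w$ a point mass. For small $\delta>0$, the approximation would distinguish value at least $\gamma(D_Y)-\delta$ from value at most $\beta(D_N)+\delta$, and Theorem \ref{thm:lower} applies.

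For Max-3AND, let $D_Y$ put mass $2/3$ on $(1,1,1)$ and $1/3$ on $(-1,-1,-1)$. Let $D_N$ be uniform on the three strings with exactly one $-1$. All means are $1/3$, and
\[
\gamma(D_Y)=\frac23\ ,\qquad \beta(D_N)=\max_{0\leq p\leq1}p^2(1-p)=\frac4{27}\ . \qedhere
\]
\end{proof}

Every sketching ratio computed in \cite{BHPSV} is therefore also the streaming ratio. For example, the ratio for Max-$k$AND with odd $k\geq 3$ is $2^{-(k-1)}(1-k^{-2})^{(k-1)/2}$.

The \emph{monarchy} predicate is satisfied when $(k-2)x_1+x_2+\dots+x_k>0$. A random assignment satisfies it with probability $1/2$. It is not symmetric, and here we use the fixed entries.

\begin{corollary}\label{cor:mon}
For every $k\geq5$ and $\epsilon>0$, a single-pass $(1/2+\epsilon)$-approximation of Max-$k$Monarchy needs $\Omega(\sqrt n)$ space.
\end{corollary}

\begin{proof}
Let $b=1/(2^{k-2}-k+1)$ and $\mu=(-b,1,b,\dots,b)$. For $k\geq5$ we have $2^{k-2}\geq2(k-1)$, so $0<b\leq1/(k-1)$.

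Let $D_Y$ put mass $(1+b)/2$ on $(-1,1,1,\dots,1)$ and mass $(1-b)/2$ on $(1,1,-1,\dots,-1)$. Its mean is $\mu$. Both strings satisfy the predicate, so $\gamma(D_Y)=1$.

To define $D_N$, use the coordinates $z=(-x_1,x_2,\dots,x_k)$. Set $z_2=1$, and give the other $k-1$ coordinates the density $1+b\sum_{i\neq2}z_i$ with respect to the uniform distribution. This density is nonnegative because $b\leq1/(k-1)$. The mean of $x$ is again $\mu$, so $(D_Y,D_N)$ is a two-level pair. Moreover, $\E\prod_{i\in J}z_i=0$ whenever $|J|\geq3$, since such a $J$ has at least two elements other than $2$.

The function $2f-1$ agrees with $x_1$ except at the two points where all the $z_i$ are equal. Hence
\[
2f(x)-1=x_1+2\prod_{i=1}^k\frac{1+z_i}2-2\prod_{i=1}^k\frac{1-z_i}2=x_1+2^{2-k}\sum_{|J|\text{ odd}}\ \prod_{i\in J}z_i\ .
\]
Only the linear terms have nonzero mean under $D_N$. So for every $\theta$,
\[
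2\,\E_{a\sim D_N}f(\theta a)-1=\theta\left(-b+2^{2-k}\big(1+(k-1)b\big)\right)=0
\]
by the choice of $b$. Thus $\beta(D_N)=1/2$, and Theorem \ref{thm:lower} applies.
\end{proof}

\end{document}
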